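# The exponent pairs (3/20, 13/20) and (1/12, 3/4)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $(3/20,13/20)$ and $(1/12,3/4)$ are exponent pairs. The first improves Bourgain's pair $(13/84,55/84)$. It shows that every Lerch zeta-function is $O(|t|^{3/20+\varepsilon})$ on the critical line. The main new tool is a large-values theorem that replaces the twelfth moment in the Bombieri–Iwaniec method.

## 1. Introduction

Hiary, Patel and Yang [HPY] prove $|\zeta(1/2+it)|\le0.618\,t^{1/6}\log t$ by making van der Corput's third derivative test explicit. Behind such bounds lies van der Corput's problem of estimating
$$S=\sum_{n\in\mathcal I}e(f(n)),\qquad f(x)=T\Phi(x/M),$$
where $e(x)=e^{2\pi ix}$, $\mathcal I\subset[M,2M]$ is an interval and $T\to\infty$.

We use the conventions of [TTY]. The function $\Phi$, which may vary with $T$, is a *model phase*: for some fixed $s>0$, the function $\Phi'(u)-u^{-s}$ and each of its derivatives are $o(1)$ on $[1,2]$. Let $\beta(\alpha)$ be the least exponent such that $S\ll T^{\beta(\alpha)+o(1)}$ whenever $M=T^{\alpha+o(1)}$. A pair $(k,l)$ is an *exponent pair* if $S\ll(T/M)^{k+o(1)}M^{l+o(1)}$ for $M\le T$. Equivalently, $\beta(\alpha)\le k+(l-k)\alpha$ on $[0,1]$.

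The exponent pair conjecture asserts that $(0,1/2)$ is an exponent pair. The usual measure of progress is the least $\theta$ for which $(\theta,\theta+1/2)$ is known to be one.

| $\theta$ | Source |
|---|---|
| $1/6=0.1666\ldots$ | van der Corput |
| $9/56=0.1607\ldots$ | Bombieri–Iwaniec [BI], Huxley–Watt [HW] |
| $32/205=0.1560\ldots$ | Huxley [Hu2] |
| $13/84=0.1547\ldots$ | Bourgain [Bo], the best previous value known to us |
| $3/20=0.15$ | this paper |

**Theorem 1.** *Both $(3/20,13/20)$ and $(1/12,3/4)$ are exponent pairs.*

The second pair is the fourth derivative test $S\ll M(T/M^4)^{1/12}T^{o(1)}$ for all model phases. This bound was known for $\alpha\le1/3$ [Ro, HB] and for $\alpha\ge5/12$ [Bo]. To our knowledge it was not known throughout the range between.

**Corollary 2.** *Fix $\lambda\in\mathbb R$ and $0<a\le1$. Let $L(s)$ be the continuation of $\sum_{n\ge0}e(\lambda n)(n+a)^{-s}$. For $|t|\ge2$,*
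$$L(\tfrac12+it)\ll|t|^{3/20+\varepsilon},\qquad L(\tfrac23+it)\ll|t|^{1/12+\varepsilon}.$$

This includes $\zeta(s)$. A recent preprint [AC] reports a proof of the Riemann hypothesis, which we have not examined. That result would supersede Corollary 2 for $\zeta$, and its analogue for Dirichlet $L$-functions would do so for rational $\lambda$ and $a$. Neither is known to imply Theorem 1, or Corollary 2 for general parameters, where there is no Euler product. We do not compute the implied constants.

### The method

The Bombieri–Iwaniec method reduces $S$ to the values of a four-parameter sum $F$, of length $H$, at $H^4$ points in a region of volume $H^6$. Bourgain's sharp twelfth moment bounds the average of these values by $H^{2/3+\varepsilon}$. We obtain $H^{3/5+\varepsilon}$, which is what square-root cancellation in the twentieth moment would give.

Where a suitable square function has its expected size, we use $L^{20}$ decoupling. We show that it is rarely larger by using cone decoupling, together with the fact that the third derivative of the phase of $F$ is bounded below at the relevant points.

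We borrow the following ideas:

- the high–low method and its use of cones [GMW, GM], and the broad–narrow decomposition [BG];
- refined decoupling [GIOW], of which Lemma 3 is a weighted variant (compare [CLPY]);
- the reduction of cones to curves [BD];
- superlevel estimates [FGM], recently used in the double large sieve in [CGZZ, Wa].

Related small cap estimates appear in [Gl, JO]. The arithmetic in §6 follows [BI, HW, Hu1], and we prove what we need of it.

### Quoted results

Besides Weyl differencing, Poisson summation and stationary phase, we use the following.

**(Q1)** $\beta(1-\alpha)=\frac12-\alpha+\beta(\alpha)$ for $0\le\alpha\le1$. See [TTY].

**(Q2)** $\beta(\alpha)\le\frac1{12}+\frac23\alpha$ for $0\le\alpha\le\frac13$. This follows from [HB, Theorem 1] with $k=4$.

**(Q3)** If $|\varphi'''|\asymp\lambda$ on an interval of length at most $\ell$, where $\ell\ge1$, then $\sum e(\varphi(h))\ll\ell\lambda^{1/6}+\ell^{1/2}\lambda^{-1/6}$. See [Ti, Theorem 5.11].

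**(Q4)** If $|a_h|\le1$ on an interval of length $\ell\ge1$, then $\int_{[0,1]^2}|\sum a_he(\xi_1h+\xi_2h^2)|^6d\xi\ll\ell^{3+\varepsilon}$. This is the classical quadratic mean value theorem.

**(Q5) Decoupling** [BD, BDG]. Let $\Gamma_n(s)=(s,\dots,s^n)$. For $1\le i\le D$, let $h_i$ be a trigonometric polynomial on $\mathbb R^n$ with frequencies within $O(D^{-n})$ of $\Gamma_n([\frac{i-1}D,\frac iD])$. For $p\ge2$ and any large fixed $E$,
$$\int_{|z|\le D^n}\Big|\sum_ih_i\Big|^p\ll D^{\kappa(n,p)+\varepsilon}\Big(\sum_i\Big(\int|h_i|^p(1+|z|/D^n)^{-E}dz\Big)^{2/p}\Big)^{p/2},$$
where $\kappa(n,p)=\frac12\max(0,p-n(n+1))$.

## 2. Two lemmas

In §§2–4, $m$ is a large fixed integer. The integer $D$ is a small power of the main parameter, and the power tends to $0$ as $m\to\infty$. Implied constants may depend on $m$. We write $P\lessapprox Q$ if $P\ll D^CQ$ with $C$ *absolute*.

Intervals are half-open. We divide an interval repeatedly into $D$ equal *children*, and the intervals obtained after $j$ divisions have *level* $j$. Our functions on $\mathbb R^d$ are periodic in the first two variables, and we integrate those variables over one period. Convolutions are taken over $\mathbb R^d$.

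**Lemma 3.** *Let $f_1,\dots,f_D$ be trigonometric polynomials and let $U_1,\dots,U_D,W$ be positive continuous functions on $\mathbb R^d$. Suppose that a linear map $L:\mathbb R^n\to\mathbb R^d$, a vector $\xi_0$ and a constant $A$ satisfy:*

*(a) for each frequency $\xi$ of $f_i$, the point $L^{\mathsf T}(\xi-\xi_0)$ is within $O(D^{-n})$ of $\Gamma_n([\frac{i-1}D,\frac iD])$;*

*(b) each $U\in\{U_1,\dots,U_D,W\}$ obeys $U(x+Lz)\ll(1+|z|/D^n)^AU(x)$ for all $x,z$.*

*Then, for $p\ge2$,*
$$\int\frac{|\sum f_i|^p}{(\sum U_i)^{p/2-1}}\,W\ll D^{\kappa(n,p)+\varepsilon}\sum_i\int\frac{|f_i|^p}{U_i^{p/2-1}}\,W.$$
*Without (a) and (b), the inequality holds with the factor $D^{p/2}$.*

*Proof.* For $b_i\ge0$, Hölder's inequality gives
$$\Big(\sum b_i^2\Big)^{p/2}\le\Big(\sum U_i(x)\Big)^{p/2-1}\sum b_i^p\,U_i(x)^{1-p/2}.\tag{1}$$
With Cauchy's inequality this proves the last assertion.

For the first, fix $x$ and apply (Q5) to $z\mapsto e(-\xi_0\cdot Lz)f_i(x+Lz)$, followed by (1). Multiply by $W(x)(\sum U_i(x))^{1-p/2}$. Replacing $(x,z)$ by $(x+Lz,-z)$ shows that (b) also gives a lower bound for $U(x+Lz)$. We may therefore evaluate every weight at $x+Lz$ instead of $x$, at the cost of lowering $E$ by $Ap/2$. Take $E>Ap/2+n$ and integrate in $x$. By translation invariance, the $z$-integrals on both sides contribute factors $\asymp D^{n^2}$, which cancel. ∎

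We shall *iterate* Lemma 3 through $O(m)$ levels with $\varepsilon=1/m$. The function and the weight attached to an interval will be the sums of those attached to its children. An absolutely bounded number of levels may be crossed using the last assertion of the lemma. The total loss is then $\lessapprox$ the product of the factors $D^{\kappa(n,p)}$ over the other levels.

**Lemma 4.** *Let $|\varphi'''|\asymp1/Y$ on an interval of length $\ell$, where $1\le Y\le D^{O(m)}$. Partition it into intervals $\omega=[h_\omega,h_\omega+b)$, with $Y^{1/3}\le b\le D^2Y^{1/3}$. Put*
$$V_\omega=\sum_{0\le d\le b}\frac b{1+b\|d\varphi''(h_\omega)\|}.$$
*Then $|\sum_{h\in\omega'}e(\varphi(h))|^2\lessapprox V_\omega$ for every interval $\omega'\subset\omega$, and $\sum_\omega V_\omega\lessapprox\ell+Y^{2/3}$.*

*Proof.* On $\omega$, the function $\varphi$ differs from its quadratic Taylor polynomial by a function of variation $O(D^6)$. Partial summation and Weyl differencing give the first claim.

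In the second sum, $d=0$ contributes $\ell$. For $d\ge1$, the numbers $d\varphi''(h_\omega)$ are monotone, have gaps $\asymp db/Y$, and span a range $O(d\ell/Y)$. Those in one unit interval contribute $\ll b+Y(db)^{-1}\log(2b)\lessapprox Y/(db)$. Finally,
$$\sum_{1\le d\le b}\Big(1+\frac{d\ell}Y\Big)\frac Y{db}\lessapprox Y^{2/3}+\ell.\qquad∎$$

## 3. A twelfth moment

For a fixed compact interval $I\subset(0,\infty)$, write $I'=[\frac12\min I,\,2\max I]$.

**Proposition 5.** *Let $\ell,Y\ge2$. On an interval $J$ of length $\ell$, let the real functions $\psi,\chi$ satisfy*
$$|\psi'''|\asymp1/Y,\qquad\psi^{(4)}\ll1/(Y\ell),\qquad|\chi'''|\le c/Y,$$
*where $c$ is a sufficiently small constant. Put $\varphi_\xi(h)=\xi_1h+\xi_2h^2+\xi_3\psi(h)+\chi(h)$. Then*
$$\int_{[0,1]^2\times I}\Big|\sum_{h\in J}e(\varphi_\xi(h))\Big|^{12}d\xi\ll(\ell Y)^\varepsilon(\ell^6+\ell^3Y^2).$$

*Proof.* Let $D=\lceil(\ell Y)^{1/m}\rceil$, and write $F_\rho$ for the sum over an interval $\rho$. If $\ell<DY^{1/3}$, use (Q4) and $|F_J|^6\ll D^6Y^2$.

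Otherwise choose $k$ with $b=\ell D^{-k}\in[DY^{1/3},D^2Y^{1/3})$. For $\omega$ of level $k$, form $V_\omega(\xi)$ from $\varphi_\xi$. Lemma 4 applies whenever $\xi_3\in I'$. We iterate Lemma 3 with $n=3$, $p=12$ and
$$U_\rho=\sum_{\omega\subset\rho}V_\omega^{3/5},\qquad W=(1+D\operatorname{dist}(\xi_3,I))^{-20m}.$$

Let $\rho$ have level $j$ with $3\le j\le k-3$, length $\ell'$ and left endpoint $h_\rho$. Write $P_y(h)=y_1h+y_2h^2+y_3\psi(h)$, and define $y=Lz$ by
$$P_y^{(i)}(h_\rho)\,\ell'^i/i!=z_i\qquad(1\le i\le3).$$
Then $y_3\ll Y|z|/\ell'^3$, and $P_y''\ll|z|/\ell'^2$ on $\rho$. Taylor's formula gives
$$P_y(h_\rho+s\ell')-P_y(h_\rho)=z\cdot\Gamma_3(s)+O(|z|D^{-j}),$$
which is (a). Condition (b) follows from $\ell'\ge D^3b$, the bound for $y_3$, and
$$V_\omega(\xi+y)\le(1+b^2|P_y''(h_\omega)|)V_\omega(\xi).$$
Consequently
$$\int|F_J|^{12}U_J^{-5}W\lessapprox\sum_\omega\int|F_\omega|^{12}V_\omega^{-3}W.$$

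The region $\xi_3\notin I'$ contributes $O(\ell^{12}D^{-20m})=O(1)$ to the right side. Elsewhere $|F_\omega|^{12}V_\omega^{-3}\lessapprox|F_\omega|^6$. By (Q4), the right side is $\lessapprox(\ell/b)b^3$.

For $\xi_3\in I$, Hölder's inequality and Lemma 4 give $U_J^5\lessapprox(\ell/b)^2(\ell+Y^{2/3})^3$. Multiply these two bounds and take $m$ large. ∎

## 4. The large-values theorem

Put
$$\gamma(t)=(t,t^2,t^{3/2},t^{1/2}),\qquad F(x)=\sum_{H\le h<2H}e(x\cdot\gamma(h/H)).$$
The function $F$ has periods $H$ and $H^2$ in $x_1$ and $x_2$.

**Theorem 6.** *Fix a compact interval $I\subset(0,\infty)$ and $C_0\ge1$. Let $H\le Y\le H^{5/4}$, $X=H^3/Y$, and*
$$\Omega=[0,H]\times[0,H^2]\times XI\times[-C_0H,C_0H].$$
*Then*
$$\frac1{|\Omega|}\int_{\Omega\cap\{|F|>H^{3/5}\}}|F|^8\ll H^\varepsilon\big(H^{14/5}+HY^{16/9}\big)\ll H^{14/5+\varepsilon}(Y/H)^2.$$

The second inequality holds because $25/9<14/5$. We prove the first.

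### 4.1. Weights

Let $D=\lceil H^{1/(12m)}\rceil$, and subdivide $[1,2)$. An interval $\tau$ of level $k$ has length $|\tau|=\delta_k=D^{-k}$ and left endpoint $t_\tau$. Let $F_\tau$ be the part of $F$ with $h/H\in\tau$.

Put $k_0=3m$, so that $\delta_{k_0}\asymp H^{-1/4}$. Define $k_1$ by $DY^{1/3}\le H\delta_{k_1}<D^2Y^{1/3}$. Then $k_0+4<k_1\le8m$.

Let $A=2000m$, and let $\mu$ be the probability measure with density proportional to
$$W(x)=\big(1+D\operatorname{dist}(x_3/X,I)+|x_4|/H\big)^{-A}.$$
This density is $\gg1/|\Omega|$ on $\Omega$. On the set
$$\mathcal G=\{x_3/X\in I',\ |x_4|\le DH\}\supset\Omega,$$
the phase of $F$ has third derivative of size $\asymp1/Y$ in $h$. Also $\mu(\mathcal G^c)\ll H^{-100}$.

For $\tau$ of level $k\in[k_0,k_1]$, define the norm
$$|y|_\tau=\sum_{i=1}^3\delta_k^i\,|y\cdot\gamma^{(i)}(t_\tau)|+|y_4|/H.$$
Both $\gamma',\gamma'',\gamma''',(0,0,0,1)$ and $\gamma',\dots,\gamma^{(4)}$ are bases of $\mathbb R^4$, uniformly on $[1,2]$. Hence $|y|\ll(\delta_k^{-3}+H)|y|_\tau$. It follows that $\delta_k^4|y|\ll|y|_\tau$ and $D|y|/X\ll|y|_\tau$. By Taylor's formula,
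$$\delta_k^i|y\cdot\gamma^{(i)}(t)|\ll|y|_\tau\qquad(t\in\tau,\ 1\le i\le3).$$
Thus $y\cdot\gamma$ has variation $O(|y|_\tau)$ on $\tau$, and $|y|_\theta\ll|y|_\tau$ for $\theta\subset\tau$.

Let $w_\tau$ be the probability density on $\mathbb R^4$ proportional to $(1+|y|_\tau)^{-A_k}$, where $A_k=A+5(k_1+1-k)$. Define
$$U_\tau=|F_\tau|^2*w_\tau,\qquad g_{\rho,k}=\sum_{\substack{\tau\subset\rho\\ \tau\text{ of level }k}}U_\tau.$$
Trivially $0<g_{\rho,k}\ll H^2$. With $\ell=H|\tau|$, we have
$$U_\tau(x+y)\le(1+|y|_\tau)^{A_k}U_\tau(x),\qquad W(x+y)\ll(1+|y|_\tau)^AW(x),\tag{2}$$
$$|F_\tau|^2\ll U_\tau,\qquad|F_\theta|^2*w_\tau\ll U_\theta\quad(\theta\subset\tau),\tag{3}$$
$$\int U_\tau^6\,d\mu\lessapprox\ell^6+\ell^3Y^2,\tag{4}$$
$$g_{\rho,k_1}\lessapprox H|\rho|+Y^{2/3}\quad\text{on }\mathcal G.\tag{5}$$

The bounds (2) follow from the triangle inequality.

For (3), use coordinates in which $|\cdot|_\tau$ is the $\ell^1$ norm. There $|F_\tau|^2$ has bounded frequencies, so it equals its convolution with a fixed Schwartz function. This gives the first bound. The second follows from the first and (2), because $A_k$ drops by $5$ at each level.

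For (4), Jensen's inequality and (2) bound the integral by $O(\int|F_\tau|^{12}d\mu)$. The set $\mathcal G^c$ is negligible. On $\mathcal G$, apply Proposition 5 for each $x_4$, with $\psi=X(h/H)^{3/2}$, $\chi=x_4(h/H)^{1/2}$, and $I'$ in place of $I$.

For (5), let $\omega$ have level $k_1$ and let $x\in\mathcal G$. Partial summation and Lemma 4 give $|F_\omega(x-y)|^2\lessapprox(1+|y|_\omega)^2V_\omega$, where $V_\omega$ is formed from the phase at $x$. Thus $U_\omega(x)\lessapprox V_\omega$, and Lemma 4 bounds the sum.

### 4.2. The square function is rarely large

**Lemma 7.** *There is a number $G$ with $H\le G\lessapprox H$ such that, for every $\sigma$ of level at most $k_0$,*
$$\int_{\{g_{\sigma,k_0}>G\}}g_{\sigma,k_0}^6\,d\mu\lessapprox|\sigma|H^3Y^{16/9}.$$

*Proof.* Write $g_k=g_{\sigma,k}$ and $g^*=\max_{k_0\le k\le k_1}g_k$.

*Step 1: high and low frequencies.* Let $k_0\le k\le k_1-4$. List the subintervals of level $k+4$ of a level-$k$ interval $\tau$ in order as $\tau_1,\dots,\tau_{D^4}$. Call $(a,b)$ *far* if $\tau_a$ and $\tau_b$ lie in children of $\tau$ that are neither equal nor adjacent. Then $|a-b|>D^3$, and
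$$|F_\tau|^2\le3\sum_{\theta\text{ child of }\tau}|F_\theta|^2+\sum_{(a,b)\text{ far}}F_{\tau_a}\overline{F_{\tau_b}}.$$
Put
$$E_\rho^{k,a,b}=\sum_{\substack{\tau\subset\rho\\ \tau\text{ of level }k}}(F_{\tau_a}\overline{F_{\tau_b}})*w_\tau.$$
By (3), $g_k\ll g_{k+1}+\sum_{\rm far}|E_\sigma^{k,a,b}|$. For $k>k_1-4$, Cauchy's inequality and (3) give $g_k\lessapprox g_{k_1}$. There are $O(m)$ levels, so (5) yields
$$g^*\lessapprox H+\max_{k,a,b}|E_\sigma^{k,a,b}|\quad\text{on }\mathcal G.$$
Choose $G\lessapprox H$ so large that the first term can be absorbed when $g^*>G$. On $\mathcal G\cap\{g^*>G\}$ we then have
$$(g^*)^6\lessapprox\sum_{k,a,b}|E_\sigma^{k,a,b}|^{10}g_{k+4}^{-4}.\tag{6}$$

*Step 2: decoupling.* Fix $k$ and a far pair $(a,b)$, and drop them from the notation. We iterate Lemma 3 down to level $k$, with $p=10$, functions $E_\rho$ and weights $g_{\rho,k+4}$.

Put $r=(a-b)\delta_{k+4}$, so that $|r|\ge\delta_{k+1}$. The frequencies of $E_\tau$ are
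$$\gamma(t)-\gamma(t')=\int_{t'}^t\gamma'(v)\,dv,\qquad t,t'\in\tau,\quad t-t'=r(1+O(D^{-3})).\tag{7}$$
Let $\rho$ have level $j$ with $3\le j\le k-3$, and let $\delta=\delta_j$. For $n=2$ or $3$, define $y=Lz$ by
$$y\cdot\gamma'(t_\rho)=0,\qquad r\delta^i\,y\cdot\gamma^{(i+1)}(t_\rho)/i!=z_i\quad(1\le i\le n),$$
with the extra condition $y_4=0$ if $n=2$. Then $|y|\ll|z|/(|r|\delta^n)$, and
$$r\,y\cdot\gamma'(t_\rho+\delta s)=z\cdot\Gamma_n(s)+O(\delta|z|)\qquad(0\le s\le1).$$
Both $\delta$ and $\delta_k/\delta$ are at most $D^{-3}$. With (7), this proves (a) for $\xi_0=0$.

On $\rho$ we have $y\cdot\gamma^{(i)}\ll|z|\delta^{1-i}/|r|$ for $1\le i\le3$. Hence, for $\theta\subset\rho$ of level $k+4$,
$$|y|_\theta\ll|z|D^{-3}+|y_4|/H.$$
By (2), condition (b) always holds for $n=2$. For $n=3$ we have $|y_4|/H\ll|z|D^{k+1+3j-12m}$, so (b) holds if $3j\le12m-k-4$.

We use $n=3$ at those levels, where $\kappa(3,10)=0$. At the other levels, which number at most $(4k-12m)/3+O(1)$, we use $n=2$, where $\kappa(2,10)=2$. With $\ell=H\delta_k$, the total loss is
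$$\lessapprox D^{(8k-24m)/3}\asymp H^2\ell^{-8/3}.$$

At level $k$, (3) gives $|E_\tau|\ll g_{\tau,k+4}$. So (4) implies
$$\int|E_\sigma|^{10}g_{k+4}^{-4}\,d\mu\lessapprox H^2\ell^{-8/3}\cdot\frac{|\sigma|H}\ell\,(\ell^6+\ell^3Y^2)=|\sigma|H^3(\ell^{7/3}+\ell^{-2/3}Y^2).$$
Since $Y^{1/3}\le\ell\le H^{3/4}$, the last bracket is at most $H^{7/4}+Y^{16/9}\le2Y^{16/9}$. Insert this in (6). The set $\mathcal G^c$ is negligible. ∎

### 4.3. Products of four separated pieces

**Lemma 8.** *Let $\sigma$ have level less than $k_0$. Let $\sigma_1,\dots,\sigma_4$ be distinct, pairwise non-adjacent children of $\sigma$, and put $B=|F_{\sigma_1}\cdots F_{\sigma_4}|^{1/4}$. For $\lambda>0$,*
$$\int_{\{B>\lambda\}}B^8\,d\mu\lessapprox|\sigma|\big(H^{10}\lambda^{-12}+HY^{16/9}\big).$$

*Proof.* Write $g=g_{\sigma,k_0}$, and let $\tau$ denote intervals of level $k_0$. For $\rho$ of level $j<k_0$, define $y=L_\rho z$ by
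$$\delta_j^i\,y\cdot\gamma^{(i)}(t_\rho)/i!=z_i\qquad(1\le i\le4).$$
Then $|y|\ll\delta_j^{-4}|z|$. Since $H\asymp\delta_{k_0}^{-4}$,
$$|L_\rho z|_\tau\ll|z|\,\delta_{k_0}/\delta_j\qquad(\tau\subset\rho).\tag{8}$$
The rescaled curve $\gamma_\rho(s)=L_\rho^{\mathsf T}(\gamma(t_\rho+\delta_js)-\gamma(t_\rho))$ equals $\Gamma_4(s)+O(\delta_j)$ and has bounded derivative.

*The region $g\le DG$.* By (2) and (8), Lemma 3 applies for $4\le j\le k_0-4$, with $n=4$, $p=20$, functions $F_\rho$ and weights $g_{\rho,k_0}$. Iteration, (3) and orthogonality in $x_1$ give
$$\int|F_{\sigma_i}|^{20}g^{-9}d\mu\lessapprox\sum_{\tau\subset\sigma_i}\int|F_\tau|^{20}U_\tau^{-9}d\mu\ll\sum_{\tau\subset\sigma_i}\int|F_\tau|^2d\mu\ll|\sigma|H.$$
Hence $\int_{\{g\le DG\}}B^{20}d\mu\lessapprox|\sigma|H^{10}$. This accounts for the first term.

*The region $g>DG$.* Put $K=|\sigma|/\delta_{k_0}$. We claim that
$$K^{-4}\int_{|z|\le K}B(x+L_\sigma z)^8\,dz\lessapprox g(x)^4.\tag{9}$$

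The determinant of $\gamma'(t_1),\dots,\gamma'(t_4)$ is a nonzero constant times
$$\prod_it_i^{-1/2}\prod_{i<j}(\sqrt{t_j}-\sqrt{t_i}),$$
and $|\det L_\sigma|\asymp|\sigma|^{-10}$. So $\det(\gamma_\sigma'(s_i))$ has constant sign and modulus $\gg D^{-6}$ when each $s_i$ lies in the rescaled $\sigma_i$. By multilinearity, the same holds when each column is replaced by an average over a subinterval. Therefore, for such $s_i$ and $s_i'$,
$$\Big|\sum_i\gamma_\sigma(s_i)-\sum_i\gamma_\sigma(s_i')\Big|\gg D^{-6}\max_i|s_i-s_i'|.$$

Expand $\prod F_{\sigma_i}$ as a sum of products $\prod F_{\tau_i}$ with $\tau_i\subset\sigma_i$, viewed as functions of $z$. By the last display, the $1/K$-neighbourhoods of their frequency sets overlap at most $O(D^{24})$ times. Multiply by $\eta(z/K)$, where $\eta$ is a Schwartz function with Fourier support in the unit ball and $|\eta|\ge1$ on the unit ball. Plancherel's theorem bounds the left side of (9) by
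$$\lessapprox K^{-4}\sum_{\tau_1,\dots,\tau_4}\int|\eta(z/K)|^2\prod_i|F_{\tau_i}(x+L_\sigma z)|^2dz.$$
By (2), (3) and (8), this is $O(g(x)^4)$, which proves (9).

Let $\Theta=\min(1,g/(DG))^A$. By (2) and (8), $\Theta W$ changes by a bounded factor under translation by $L_\sigma z$ with $|z|\le K$. Averaging over these translations and using (9), we get
$$\int_{\{g>DG\}}B^8d\mu\le\int B^8\Theta\,d\mu\lessapprox\int g^4\Theta\,d\mu\le G^{-2}\int_{\{g>G\}}g^6d\mu+G^4D^{-A}.$$
The last term is negligible, and Lemma 7 finishes the proof. ∎

### 4.4. Proof of Theorem 6

Fix $x\in\Omega$ and an interval $\sigma$. Consider the children $\sigma'$ with $|F_{\sigma'}|\ge|F_\sigma|/(2D)$. If there are at least seven, then four are pairwise non-adjacent, and $|F_\sigma|\le2DB$ for a product $B$ as in Lemma 8. Otherwise $|F_\sigma|\le12\max|F_{\sigma'}|$. Iterating from $[1,2)$ gives
$$|F|\ll D\max B+\max_{\tau\text{ of level }k_0}|F_\tau|.$$

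By Cauchy's inequality, (3) and (5),
$$|F_\tau|^2\lessapprox H^{3/4}Y^{-1/3}(H^{3/4}+Y^{2/3})\ll H^{7/6}.$$
Since $7/12<3/5$, for large $m$ and $H$ the inequality $|F|>H^{3/5}$ forces $|F|\ll DB$ for some $B$.

Apply Lemma 8 with $\lambda\asymp H^{3/5}/D$, and sum over all the products $B$. Each $\sigma$ has at most $D^4$ of them, and $\sum_\sigma|\sigma|=3m$. Taking $m$ large proves the theorem. ∎

## 5. The range $1/3<\alpha\le2/5$

From now on the letters of §§2–4 may be reused, and $P\lesssim Q$ means $P\ll T^{o(1)}Q$. We have $|f^{(i)}|\asymp T/M^i$ for each fixed $i\ge1$, and $f'''>0$.

For an exponential sum $F$ of length $K$, let $F^*$ be the largest modulus of a sum over a subinterval. We use three standard observations.

1. By partial summation, inserting a bounded weight of bounded variation gives a sum that is $O(F^*)$.
2. By completion, $F^*$ is at most the convolution of $|F|$, in the linear coefficient, with a nonnegative kernel of mass $O(\log K)$.
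3. Suppose that $\mathcal N$ boxes $Q_j$, each of volume $v$, form $\mathcal B$ intersecting ordered pairs. Then for $Z\ge0$ and $p\ge2$,
$$\sum_j\frac1v\int_{Q_j}Z\le\mathcal N^{1-2/p}(\mathcal B/v)^{1/p}\|Z\|_p.\tag{10}$$

Inequality (10) is Hölder's inequality, since $\sum1_{Q_j}$ has integral $\mathcal Nv$ and square integral at most $\mathcal Bv$.

**Proposition 9.** *For $1/3<\alpha\le2/5$, we have $\beta(\alpha)\le\frac1{12}+\frac23\alpha$.*

*Proof.* Put $Y=M^3/T$ and $N=\lfloor MT^{-1/4}\rfloor$. Then $Y\to\infty$, $Y^2\le N^3$ and $N^4\asymp YM$. Averaging over shifts gives
$$S=\frac1N\sum_r\sum_{n=1}^Ne(f(r+n))+O(N),$$
where $r$ runs over the integers with $r,r+N\in\mathcal I$.

Let $F(\xi)=\sum_{n=1}^Ne(\xi_1n+\xi_2n^2+\xi_3n^3/Y)$. By Taylor's formula, the inner sum is $O(F^*(\xi))$ throughout the box with centre
$$\big(f'(r),\ f''(r)/2,\ Yf'''(r)/6\big)$$
and sides $N^{-1},N^{-2},YN^{-3}$. Modulo the periods, these boxes lie in $[0,1]^2\times I$ for a fixed $I$. On that set, Proposition 5 gives $\|F^*\|_{12}\lesssim N^{1/2}$.

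If the boxes for $r$ and $r+d$ meet, where $d\ge1$, then $d\ll N$ and
$$\|f''(r+d)-f''(r)\|\ll N^{-2}.$$
This difference has size $\asymp d/Y$, which is much larger than $N^{-2}$. It must therefore be close to one of $O(d/Y)$ nonzero integers. Its derivative in $r$ has size $\asymp d/N^4$, so each integer accounts for $O(N^2/d)$ values of $r$. Hence $\mathcal B\ll M+N^3/Y\ll M$.

Now (10), with $p=12$ and $v=Y/N^6$, gives
$$S\lesssim M^{11/12}Y^{-1/12}+N\ll T^{1/12}M^{2/3}.\qquad∎$$

## 6. The range $2/5\le\alpha\le1/2$

**Proposition 10.** *For $2/5\le\alpha\le1/2$, we have $\beta(\alpha)\le\frac3{20}+\frac12\alpha$.*

Put
$$H=T^{1/14},\qquad R=M/H^5,\qquad N=RH,\qquad P=T/M^2=H^4/R^2.$$
Then $M/N=H^4$, $f'''\asymp1/(NR^2)$, $H^{1/2}\le R\lesssim H^2$ and $P\gtrsim1$. Our goal is
$$S\lesssim M^{1/2}T^{3/20}=R^{1/2}H^{23/5}.\tag{11}$$

### 6.1. Dissection

Choose a smooth $v\ge0$ supported in $[-1,1]$ with $\sum_jv(x-j)=1$. For a large constant $C_1$,
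$$S=\sum_jS_j+O(N),\qquad S_j=\sum_nv(n/N-j-C_1)\,e(f(n)).$$
Here $j$ runs over the $O(H^4)$ integers with $[(j-2C_1)N,(j+2C_1)N]\subset\mathcal I$. The numbers $y_j=f''(jN)$ are $O(P)$ and have gaps $\asymp R^{-2}$.

Let $a_0/q_0$ and $a_1/q_1$ be consecutive Farey fractions of order $\lfloor R\rfloor$ enclosing $y_j$, labelled so that $q_0\le q_1$. Thus $q_1>R/2$. Put $\Delta=|y_j-a_0/q_0|$. The reduced fractions
$$\frac aq=\frac{a_1+na_0}{q_1+nq_0}\qquad(n=0,1,\dots)$$
lie at distance $1/(q_0q)$ from $a_0/q_0$ and approach it in steps of at most $4R^{-2}$. Attach to $j$ the first one with $1/(q_0q)\le\Delta+R^{-2}$. Then
$$|a/q-y_j|\le4R^{-2},\qquad R/2<q\le R+\frac1{q_0(\Delta+R^{-2})}\le2R^2.$$
Each fraction is attached to $O(1)$ indices.

For $u=1,2,4,\dots$, let $\mathcal J_u$ be the set of $j$ with $uR/2<q\le uR$. If $j\in\mathcal J_u$ and $u\ge4$, then $q_0\le4R/u$ and $\Delta\le4/(uRq_0)$. Therefore
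$$|\mathcal J_u|\ll\sum_{q_0\le4R/u}(1+Pq_0)\frac R{uq_0}\lesssim H^4u^{-2}.\tag{12}$$
The final bound is trivially true for $u<4$ as well.

### 6.2. Poisson summation

Fix $j\in\mathcal J_u$. Define $x$ by $f''(x)=a/q$, and put $\mu=f'''(x)/6$. For large $C_1$, we have $n-x\asymp N$ on the support of $S_j$. Since $TN^4/M^4=H^{-2}$, the Taylor remainder after the cubic term can be absorbed in the weight. Up to a unimodular factor,
$$S_j=\sum_nv_j\Big(\frac{n-x}N\Big)\,e\Big(\frac{an(n+q)}{2q}+\frac{(b+\kappa)n}q+\mu(n-x)^3\Big).$$
Here $v_j$ has bounded derivatives and support in a fixed compact subset of $(0,\infty)$, and
$$b+\kappa=qf'(x)-ax-aq/2,\qquad b\in\mathbb Z,\quad0\le\kappa<1.\tag{13}$$

The function $e(an(n+q)/(2q))$ has period $q$. Let $\bar a\in[0,q)$ be the inverse of $a$ modulo $q$. The substitution $n\mapsto n-\bar ak$ shows that
$$\mathfrak g(k):=\sum_{n\bmod q}e\Big(\frac{an(n+q)}{2q}+\frac{kn}q\Big)=\mathfrak g(0)\,e\Big(-\frac{\bar ak^2}{2q}+\frac{\iota k}2\Big)$$
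for some $\iota\in\{0,1\}$ independent of $k$. Parseval's identity gives $|\mathfrak g(0)|=\sqrt q$. By Poisson summation,
$$|S_j|=\frac1q\Big|\sum_h\mathfrak g(b+h)\,e\Big(-\frac{hx}q\Big)\int v_j(w/N)\,e\Big(\mu w^3-\frac{(h-\kappa)w}q\Big)dw\Big|.$$

We have $\mu N^3\asymp H^2$ and $q\mu N^2\asymp uH$. By stationary phase, the integral is
$$R\,\omega_j\Big(\frac h{uH}\Big)\,e\big(-\nu(h-\kappa)^{3/2}\big)+O\Big(NH^{-20}\Big(1+\frac{|h|}{uH}\Big)^{-2}\Big),\qquad\nu=\frac2{\sqrt{27\mu q^3}}.$$
The function $\omega_j$ has support in a fixed compact subset of $(0,\infty)$, and $\omega_j,\omega_j'\ll1$.

Since $\nu(uH)^{3/2}\asymp H^2$, replacing $(h-\kappa)^{3/2}$ by $h^{3/2}-\frac32\kappa h^{1/2}$ changes the phase by a function of bounded variation. After conjugation we obtain
$$S_j\ll1+(R/u)^{1/2}\sum_KF_K^*(X_j).\tag{14}$$
Here $K\asymp uH$ runs over $O(1)$ powers of two, $F_K$ is the sum of §4 with $K$ in place of $H$, and
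$$X_j=\Big(K\Big(\frac{\bar ab+x}q+\frac\iota2\Big),\ \frac{K^2\bar a}{2q},\ K^{3/2}\nu,\ -\frac32K^{1/2}\nu\kappa\Big).$$
The third coordinate is $\asymp H^2$ and the fourth is $O(H/u)$.

### 6.3. Spacing

**Lemma 11.** *Fix $u$ and $K$. The number $\mathcal B$ of pairs $j,j'\in\mathcal J_u$ with $X_j-X_{j'}=O(1)$, modulo the periods of $F_K$, is $\lesssim H^4$.*

*Proof.* Denote the data of $j'$ by $a',q',x'$ and so on. A close pair satisfies
$$\Big\|\frac{\bar a}q-\frac{\bar a'}{q'}\Big\|\ll\frac1{(uH)^2},\qquad\frac{\mu'q'^3}{\mu q^3}=1+O(H^{-2}),\tag{15}$$
$$\Big\|\frac{2(\bar ab+x)}q-\frac{2(\bar a'b'+x')}{q'}\Big\|\ll\frac1{uH},\qquad\kappa-\kappa'\ll\frac uH.\tag{16}$$

Complete the columns $(a,q)^{\mathsf T}$ and $(a',q')^{\mathsf T}$ to matrices $\mathbf m,\mathbf m'\in SL_2(\mathbb Z)$ with lower right entries $\bar a$ and $\bar a'+nq'$. The lower left entry of $\mathbf m'\mathbf m^{-1}$ is $qq'(\bar a/q-\bar a'/q'-n)$. For a suitable integer $n$, (15) therefore gives
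$$\binom{a'}{q'}=\begin{pmatrix}A&B\\C&D\end{pmatrix}\binom aq,\qquad AD-BC=1,\qquad C\ll R^2/H^2.$$
Put $y=a/q$ and $y'=a'/q'$. Let $\mathsf x$ be the inverse function of $f''$, and let $\rho=\log(f'''\circ\mathsf x)$. The model phase condition gives
$$|\rho'|\asymp1/P,\qquad|\mathsf x^{(i)}|\asymp M/P^i\quad(1\le i\le3).$$

*Case $C\ne0$.* We have $Cy+D=q'/q$ and $A-Cy'=q/q'$. So $A,D\ll1+|C|P$. As $AD\equiv1\pmod C$, there are $\lesssim|C|P^2$ matrices with a given $C$.

There are $\lesssim1$ matrices for which $|C|P$ is below any given constant. Each contributes $O(H^4)$ pairs.

For the other matrices, (15) says that
$$3\log(Cy+D)+\rho\Big(\frac{Ay+B}{Cy+D}\Big)-\rho(y)\ll H^{-2}.$$
On the interval where the left side is defined and $\frac12\le Cy+D\le2$, its derivative has size $\asymp|C|$. Thus $y$ lies in an interval of length $O(1/(|C|H^2))$, which allows $O(R^2/(|C|H^2))$ pairs. Summing over the matrices gives $\lesssim P^2R^4/H^4=H^4$.

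*Case $C=0$.* Now $q'=q$, $y'=y+B$ and $\bar a'=\bar a$. The value $B=0$ contributes $O(H^4)$. Otherwise (15) gives
$$1\le|B|\ll B_0:=P/H^2=H^2/R^2,$$
and in particular $R\ll H$. Fix such a $B$, and define
$$g(y)=f'(\mathsf x(y))-y\,\mathsf x(y),\qquad\psi(y)=2g(y+B)-2g(y).$$
Since $g'=-\mathsf x$, we have $|\psi^{(i)}|\asymp L/P^{i-1}$ for $1\le i\le3$, where
$$L=|B|M/P=|B|R^3H\ll RH^3.$$

By (16), there is an integer $l$ with
$$2(x'-x)=l+O(R/H),\qquad al+2(b'-b)\equiv0\pmod q.$$
By (13) and (16), $2(b'-b)=q\psi(y)-Bq^2+O(u/H)$. Hence
$$\psi'(y)+l\ll R/H,\qquad\|\psi(y)+ly\|\ll1/(RH).\tag{17}$$

For a given $l$, the first condition confines $y$ to an interval of length $O(B_0/(|B|R^2))$. So each $l$ accounts for $O(B_0/|B|)$ pairs.

Apart from $O(1)$ values of $l$, there is a point $z_l$ with $\psi'(z_l)=-l$. Put $\psi^*(l)=\psi(z_l)+lz_l$. Then (17) implies
$$\|\psi^*(l)\|\ll\eta:=\frac{B_0}{|B|RH}.$$
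As a function of a real variable, $\psi^*$ is defined on an interval of length $O(L)$. Its third derivative has modulus
$$|\psi'''/\psi''^3|\asymp\lambda:=P/L^2\le1.$$

Use a Fejér kernel of degree $\asymp\min(\eta^{-1},\lambda^{-1/7})$ together with (Q3), or the trivial bound if $\eta\gg1$. The number of possible $l$ is
$$\ll L\eta+L\lambda^{1/7}+L^{1/2}\lambda^{-1/6}\ll H^2+R^{3/7}H^{19/7}+R^{7/6}H^{11/6}\ll R^{3/7}H^{19/7}.$$
Multiply by $B_0/|B|$ and sum over $B$. The result is $\lesssim H^{33/7}R^{-11/7}\le H^4$, because $R\ge H^{1/2}$. ∎

### 6.4. Proof of Proposition 10

First suppose $u\le H^{1/8}$. Apply Theorem 6 to $F_K$ with $Y=Ku^2\le K^{5/4}$. For suitable fixed $I$ and $C_0$, the unit cubes centred at the $X_j$ lie in $\Omega$ modulo the periods, and $|\Omega|\asymp K^6u^{-2}$. Splitting $|F_K|$ at height $K^{3/5}$ and using completion, we get
$$F_K^*\lesssim K^{3/5}+Z,\qquad\int_\Omega Z^8\lesssim K^6u^{-2}\cdot K^{14/5}u^4\asymp K^{24/5}H^4u^6.$$
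By partial summation, $F_K^*(X_j)\ll F_K^*$ throughout the cube centred at $X_j$. So (10), (12) and Lemma 11 give
$$\sum_{j\in\mathcal J_u}F_K^*(X_j)\lesssim K^{3/5}\Big(H^4u^{-2}+(H^4u^{-2})^{3/4}(H^4)^{1/8}(H^4u^6)^{1/8}\Big)\ll H^{23/5}.$$
By (14), these indices contribute $\lesssim R^{1/2}H^{23/5}$ to $S$.

Now suppose $u>H^{1/8}$. The phase of $F_K$ at $X_j$ has third derivative of size $\asymp1/(Hu^3)$. By (Q3),
$$F_K^*(X_j)\ll H^{5/6}u^{1/2}+H^{2/3}u.$$
By (12) and (14), the contribution to $S$ is
$$\lesssim R^{1/2}H^4\big(H^{5/6}u^{-2}+H^{2/3}u^{-3/2}\big)\ll R^{1/2}H^{4+7/12}.$$

There are $O(\log T)$ values of $u$. The remaining errors are $O(N+H^4)$, which is smaller than the right side of (11). This proves (11). ∎

## 7. Proofs of the main results

*Proof of Theorem 1.* The lines $\frac1{12}+\frac23\alpha$ and $\frac3{20}+\frac12\alpha$ cross at $\alpha=\frac25$, and the first is the lower one to the left of that point. By (Q2) and Propositions 9 and 10, $\beta$ lies on or below both lines on $[0,\frac12]$.

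By (Q1), $\beta(\alpha)-\alpha/2$ is symmetric about $\frac12$. So on $[\frac12,1]$,
$$\beta(\alpha)\le\tfrac3{20}+\tfrac12\alpha\le\tfrac1{12}+\tfrac23\alpha.$$
Both bounds therefore hold on $[0,1]$, which is the theorem. ∎

*Proof of Corollary 2.* By conjugation, assume $t$ is large and positive. Let $(k,l)$ be either pair, and let $s=l-k+it$. For a large constant $C$,
$$L(s)=\sum_{0\le n\le Ct}e(\lambda n)(n+a)^{-s}+O(1).$$
For $\lambda\notin\mathbb Z$ this follows from the Kusmin–Landau lemma. For $\lambda\in\mathbb Z$ it is the usual truncation of the Hurwitz zeta-function.

Split the sum into dyadic blocks $n\asymp M$. Blocks with $M\le t^\varepsilon$ are bounded trivially. For $t^\varepsilon<M\le t/\log t$, the phase $\frac t{2\pi}\log(n+a)-\lambda n$ comes from a model phase. By Theorem 1 and partial summation, such a block is $O(t^{k+\varepsilon})$. For $M>t/\log t$, van der Corput's second derivative test bounds the block by $O(t^\varepsilon)$. Summing over the blocks proves the corollary. ∎
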